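\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\setm}{\setminus}
\newcommand{\subs}{\subseteq}
\newcommand{\om}{\omega}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Tr}{\operatorname{Tr}}
\def\<{\langle}
\def\>{\rangle}

\title{Tall scattered spaces and squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, consistently with $2^\om$ arbitrarily large, a sequence of
length $<\om_4$ of infinite cardinals $\le 2^\om$ is the cardinal sequence
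of a locally compact scattered space whenever it does not jump up at an
ordinal of cofinality $\ge\om_2$. In particular, such a space can have
countable width and height $\om_3$. We also prove in ZFC that no locally
compact scattered space has $\om_5$ countably infinite levels.
\end{abstract}

\maketitle

\section{Introduction}

An {\em LCS space} is a locally compact scattered Hausdorff space. We write
$I_\alpha(X)$ for its $\alpha$th Cantor--Bendixson level and
$I_{<\alpha}(X)$ for the union of the earlier levels. The sizes of the
infinite levels, listed in order, form the {\em cardinal sequence} of $X$.
The space is {\em thin} if all its levels are countable.

Baumgartner and Shelah \cite{BS} forced a thin LCS space of height $\om_2$,
and Mart\'\i nez \cite{Ma2} obtained every height below $\om_3$. Wide levels
were treated by Soukup.

\begin{theorem}[Soukup, \cite{So}]\label{tm:soukup}
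Under GCH, for each regular $\lambda\ge\om_2$ there is a cardinal preserving
extension in which $2^\om=\lambda$ and all $\om_2$-sequences of infinite
cardinals $\le\lambda$ are cardinal sequences of LCS spaces.
\end{theorem}

Mart\'\i nez and Soukup \cite{MS} extended this to the sequences of length
$<\om_3$ which take the value $\om$ at all ordinals of cofinality $\om_2$.
As far as we know, it has remained open whether a thin LCS space can have
height $\om_3$. Our main result answers this question.

\begin{theorem}\label{tm:main}
Assume GCH and let $\lambda\ge\om_3$ be regular. There is a cardinal
preserving generic extension in which $2^\om=\lambda$ and the following
holds. If $\theta<\om_4$ and $\<s_\alpha:\alpha<\theta\>$ is a sequence of
infinite cardinals $\le\lambda$ such that
\begin{equation}\tag{$*$}\label{star}
\cf(\alpha)\ge\om_2\ \Longrightarrow\
s_\alpha\le s_\xi\text{ for all sufficiently large }\xi<\alpha,
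\end{equation}
then it is the cardinal sequence of an LCS space. In particular, there are
thin LCS spaces of all heights below $\om_4$.
\end{theorem}

For $\lambda\ge\om_3$ this contains the theorems quoted above. Condition
\eqref{star} cannot be dropped. By \cite[Proposition 1.1]{MS} (see Lemma
\ref{lm:bounded}) it is necessary for sequences with values in a set
$\{\om,\kappa\}$, so for these Theorem \ref{tm:main} gives a
characterization.

A thin LCS space has height $<(2^\om)^+$, and one might hope that every such
height is attained in a suitable model with large continuum. This is false.

\begin{theorem}[ZFC]\label{tm:bound}
For each infinite cardinal $\kappa$, an LCS space has at most $\kappa^{+4}$
nonempty levels of size $\le\kappa$. In particular, every thin LCS space has
height $<\om_5$.
\end{theorem}

We have not been able to decide whether a thin LCS space can have height
$\om_4$. Nor do we characterize the sequences in which \eqref{star} fails at
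a limit of uncountable levels only.

The proof of Theorem \ref{tm:main} has three steps.
\begin{enumerate}[(I)]
\item Using squares and Soukup's semimorass we isolate a family of
``{\em tight models}'' whose intersections are controlled by walks
(Section \ref{sc:models}).
\item With these models as side conditions we force a space of height
$\om_3$ with a thin stem (Theorem \ref{tm:space}).
\item We build all the required spaces from this one without further forcing
(Section \ref{sc:construction}).
\end{enumerate}
Theorem \ref{tm:bound} is proved independently in Section \ref{sc:bound}.

Walks are due to Todorcevic \cite{To}. Side conditions taken from a fixed
stationary family occur in Koszmider \cite{Ko} and in \cite{So}; see also
\cite{JK}. Asper\'o and Bagaria used side conditions to force height $\om_2$;
see \cite{MW}. The idea of prescribing levels for intermediate points comes
from \cite{Ma1} and \cite{EV}, and that of working with a nontransitive
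neighborhood assignment from \cite{JS}. Step (III) develops the insertion
technique of \cite{MS}. Section \ref{sc:bound} is modelled on Shelah's club
guessing and his proof of the bound $\aleph_{\om_4}$ in \cite{Sh}.

\section{Walks and tight models}\label{sc:models}

We need the following consequence of the existence of a strongly stationary
strong semimorass.

\begin{proposition}[{\cite[Theorem 2.3 and Lemma 2.10]{So}}]\label{pr:morass}
If $2^\om=\om_1<\lambda=\lambda^{\om_1}$, then some $\sigma$-complete
$\om_2$-c.c.\ poset forces that $\lambda^{\om_1}=\lambda$ and that there are
a stationary $\mc F\subs[\lambda]^\om$ and a parameter $w$ with the following
property. If $\chi$ is large and regular, $M,N\prec H(\chi)$ are countable
and contain $w$, $M\cap\lambda$ and $N\cap\lambda$ are in $\mc F$, and
$M\cap\om_1<N\cap\om_1$, then $M\cap N\cap\lambda$ is covered by a countable
element of $N$.
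\end{proposition}

Starting from GCH, add $\square_{\om_1}$ and $\square_{\om_2}$ by the usual
forcings, which preserve cofinalities and GCH, and then apply Proposition
\ref{pr:morass}. In this section and the next we work in the resulting model.
It satisfies CH, $\lambda^{\om_1}=\lambda\ge\om_3$, and both squares.

For a set $X$ of ordinals, $\acc(X)$ is the set of limit ordinals $\gamma>0$
with $\sup(X\cap\gamma)=\gamma$. Fix a $\square_{\om_2}$-sequence
$\<C_\eta:\eta<\om_3\>$. Thus for limit $\eta$ the set $C_\eta$ is club in
$\eta$, $\tp(C_\eta)\le\om_2$, and $C_\gamma=C_\eta\cap\gamma$ for
$\gamma\in\acc(C_\eta)$. Put $C_{\eta+1}=\{\eta\}$. Fix also a
$\square_{\om_1}$-sequence $\<D_\eta:\eta<\om_2\>$. For a limit $\gamma<\om_3$
with $\cf(\gamma)\le\om_1$ let
\[
E_\gamma=\{\xi\in C_\gamma:\tp(C_\gamma\cap\xi)\in D_{\tp(C_\gamma)}\}.
\]
This is a cofinal subset of $C_\gamma$.

For $\alpha<\eta<\om_3$ put $\st(\alpha,\eta)=\min(C_\eta\setm\alpha)$. The
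{\em walk} from $\eta$ to $\alpha$ starts at $\eta$ and applies
$\st(\alpha,\cdot)$ until it reaches $\alpha$. Let $\Tr(\alpha,\eta)$ be the
set of its terms. We often use that if $\zeta\in\Tr(\alpha,\eta)$ and
$\alpha\le\beta\le\zeta$, then the walks from $\eta$ to $\alpha$ and to $\beta$
coincide down to $\zeta$.

Fix a large regular $\chi$. A {\em model} is an elementary submodel of
$\<H(\chi),\in,<_\chi\>$, where $<_\chi$ is a well-ordering, which contains
$\lambda$, $\mc F$, $w$ and the two square sequences. Intersections of models
are models. For a model $M$ write $\acc(M)=\acc(M\cap\om_3)$ and
\[
\pi_M(\alpha)=\min\big(((M\cap\om_3)\cup\{\om_3\})\setm\alpha\big).
\]
For countable $M$ put $h(M)=M\cap\om_1$.

\begin{definition}
Let $N_2\in N_1$ be countably closed models with $\om_i\subs N_i$ and
$|N_i|=\om_i$ for $i=1,2$, and $\cf(N_2\cap\om_3)=\om_2$. Let $N_0$ be a
countable model with $N_1,N_2\in N_0$ and $N_0\cap\lambda\in\mc F$. The models
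of the form $N_1\cap N_2$ or $N_0\cap N_1\cap N_2$ are called {\em tight}.
\end{definition}

By CH and the stationarity of $\mc F$, each element of $H(\chi)$ belongs to a
countable tight model and to an uncountable one.

\begin{lemma}\label{lm:tight}
Let $M$ be a tight model and $\gamma\in\acc(M)$.
\begin{enumerate}[(a)]
\item If $\eta\in M\cap\om_3$, $\xi=\pi_M(\alpha)\le\eta$ and $C_\eta$ meets
$[\alpha,\xi)$, then $\xi\in\acc(C_\eta)$.
\item If $\delta=\pi_M(\gamma)<\om_3$, then $C_\gamma=C_\delta\cap\gamma$.
\item If $\alpha\in M\cap\gamma$, then $\Tr(\alpha,\gamma)\setm\{\gamma\}\subs M$.
An ordinal $\xi\in C_\gamma\cup\{\gamma\}$ is in $M$ iff
$\tp(C_\gamma\cap\xi)\in M$.
\item $E_\gamma\subs M$. If $M$ is countable, then $\tp(E_\gamma)\le h(M)$,
with equality iff $\gamma\notin M$.
\item If $M$ and $N$ are countable and tight and $h(M)<h(N)$, then
$M\cap N\cap\lambda$ is covered by a countable element of $N$.
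\end{enumerate}
\end{lemma}

\begin{proof}
(a) and (b) hold for all models. For (a), $\sup(C_\eta\cap\xi)$ belongs to
$M\cap[\alpha,\xi]$, so it is $\xi$. For (b), $\st(\alpha,\delta)\in
M\cap\gamma$ for all $\alpha\in M\cap\gamma$, so $\gamma\in\acc(C_\delta)$.

(c) We have $M\cap\om_3=K\cap\beta$, where $K$ is $N_1$ or $N_0\cap N_1$ and
$\beta=N_2\cap\om_3\in K$. As $\cf(\beta)=\om_2$, we have $\gamma<\beta$. By
(b), $C_\gamma$ is an initial segment of $C_{\pi_K(\gamma)}\in K$, and (c)
follows from the elementarity of $K$.

(d) Let $\gamma_1=\tp(C_\gamma)$. By (c), $\gamma_1\in\acc(M\cap\om_2)$, and
$\gamma\in M$ iff $\gamma_1\in M$. If $M$ is uncountable, then
$\gamma_1\subs M$ and so $C_\gamma\subs M$. If $M$ is countable, then
$M\cap\om_2=N_0\cap\beta'$, where $\beta'=N_1\cap\om_2\in N_0$ has cofinality
$\om_1$. So the proof of (c) applies to $D_{\gamma_1}$. It shows that
$\gamma_2=\tp(D_{\gamma_1})=\tp(E_\gamma)$ is a limit point of $M\cap\om_1$,
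and that $\gamma_1\in M$ iff $\gamma_2\in M$. Hence $\gamma_2\le h(M)$,
$D_{\gamma_1}\subs M$ and $E_\gamma\subs M$.

(e) Write $N=N_0\cap N_1\cap N_2$. Proposition \ref{pr:morass} gives a
countable $Z\in N_0$ covering $M\cap N\cap\lambda$. By countable closure,
$Z\cap N_1\cap N_2\in N$.
\end{proof}

\begin{lemma}\label{lm:walk}
Let $M,N$ be countable tight models with $h(N)\le h(M)$. Suppose that
$\eta\in M\cap N\cap\om_3$ or $\eta\in\acc(M)\cap\acc(N)$. Let $\alpha\in N$,
$\alpha\le\eta$, and $\zeta=\min((M\cap N\cap\om_3)\setm\alpha)$. Then
$\zeta\in\Tr(\alpha,\eta)$. If $\zeta>\alpha$, then $\cf(\zeta)=\om_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:tight}(d), $\zeta$ exists and $\zeta\le\eta$. If
$0<\nu\in M\cap N\cap\om_2$, then $N\cap\nu\subs M$, since both models contain
the least surjection $\om_1\to\nu$.

Suppose $\zeta<\eta$. Then $\st(\zeta,\eta)\in M\cap N$, so its position in
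$C_\eta$ is in $M\cap N\cap\om_2$. The position of $\st(\alpha,\eta)$ is no
larger and lies in $N$, hence in $M$. So $\st(\alpha,\eta)\in M\cap N$, and
therefore $\st(\alpha,\eta)\ge\zeta$. Repeating this, the walk reaches $\zeta$.

If $\alpha<\zeta$ and $\cf(\zeta)\le\om_1$, the least cofinal map
$\om_1\to\zeta$ sends some element of $h(N)$ into
$M\cap N\cap[\alpha,\zeta)$. This is impossible.
\end{proof}

\begin{lemma}\label{lm:closure}
Let $\mc M$ be a finite family of tight models and let $N$ be a model. Every
finite $a\subs\om_3$ is contained in a finite $b\subs\om_3$ which is closed
under $\st$, under $\pi_M$ for $M\in\mc M$ (when the value is below $\om_3$),
and under the map $\alpha\mapsto\sup(N\cap\alpha)$ for $\alpha\notin N$.
\end{lemma}

\begin{proof}
The least closed $b\supseteq a$ is countable. Suppose it is infinite, and let
$\gamma$ be its largest accumulation point. Then $b\setm\gamma$ is finite.
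Choose $\beta\in E_\gamma$ above $a\cap\gamma$, above each of the sets
$M\cap\gamma$ ($M\in\mc M$) and $C_\eta\cap\gamma$ ($\eta\in b\setm\gamma$)
which is bounded in $\gamma$, and above each $\sup(N\cap\eta)<\gamma$
($\eta\in b\setm\gamma$). Those sets $M\cap\gamma$ and $C_\eta\cap\gamma$ which
are unbounded in $\gamma$ contain $\beta$, by Lemma \ref{lm:tight}(d) and
coherence. So $b\setm(\beta,\gamma)$ is closed and contains $a$, a
contradiction.
\end{proof}

\section{A space of height $\om_3$}

For $\alpha<\om_3$ let $T_\alpha=\{\alpha\}\times\om$ if $\cf(\alpha)=\om_2$,
and $T_\alpha=\{\alpha\}\times\lambda$ otherwise. Put
$T=\bigcup_{\alpha<\om_3}T_\alpha$, $T_{\om_3}=\emptyset$ and
$T_{<\alpha}=\bigcup_{\xi<\alpha}T_\xi$. The {\em level} $\ell(x)$ of $x\in T$
is its first coordinate. The elements of $S=\om_3\times\om$ are the
{\em stem points}.

\begin{theorem}\label{tm:space}
There is a cardinal preserving poset $P$ which forces that $2^\om=\lambda$ and
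that $T$ carries an LCS topology, with compact open sets $U_x$ for $x\in T$,
such that
\begin{enumerate}[(X1)]
\item $x\in U_x\subs\{x\}\cup(S\cap T_{<\ell(x)})$;
\item $x$ is in the closure of $S\cap T_\alpha$ for every $\alpha<\ell(x)$;
\item if $\ell(x)=\xi+1$, then $U_x\setm\{x\}$ is the disjoint union of the
sets $U_v$, $v\in U_x\cap T_\xi$.
\end{enumerate}
\end{theorem}

By (X1) and (X2), $I_\alpha(T)=T_\alpha$, and $S$ is a thin stem in the sense
of \cite{So}.

Our side conditions are the traces $M\cap\lambda$ of countable tight models.
We use the same letter for a model and its trace, and a point of $T$ is said
to be in $M$ if both its coordinates are. Note that $M$ contains all stem
points whose level is in $M$. A condition approximates, for finitely many $z$,
the {\em row} $r(z)=\{x:z\in U_x\}$. We use a dummy point $*$ with
$r(*)=\emptyset$.

\begin{definition}
$P$ consists of the triples $\<A,r,\mc M\>$, where $A\subs T$ is finite,
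$r:A\to\mc P(A)$, $\mc M$ is a finite set of traces of countable tight models,
and every $z\in A$ satisfies (P1)--(P3).
\begin{enumerate}[(P1)]
\item $z\in r(z)$, and the other elements of $r(z)$ have level $>\ell(z)$.
The set $r(z)$ has at most one stem point on each level. If $z\notin S$, then
$r(z)=\{z\}$.
\end{enumerate}
Let $z^\xi$ be the stem point in $r(z)\cap T_\xi$, or $*$ if there is none.
Put $*^\xi=*$.
\begin{enumerate}[(P1)]\setcounter{enumi}{1}
\item If $\ell(z)<\eta<\om_3$ and $\xi=\st(\ell(z),\eta)$, then
$r(z)\cap T_\eta=r(z^\xi)\cap T_\eta$.
\item If $M\in\mc M$ and $\xi=\pi_M(\ell(z))$, then $r(z)\cap M=r(u)\cap M$ for
some $u\in(A\cap M\cap T_\xi)\cup\{*\}$.
\end{enumerate}
Write $p=\<A_p,r_p,\mc M_p\>$. Let $p\le q$ iff $A_p\supseteq A_q$,
$\mc M_p\supseteq\mc M_q$, $r_p(z)\cap A_q=r_q(z)$ for $z\in A_q$, and for each
$z\in A_p$ there is $x\in A_q\cup\{*\}$ with $r_p(z)\cap A_q=r_q(x)$.
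\end{definition}

\begin{lemma}\label{lm:iterate}
In any condition, if $\zeta\in\Tr(\ell(z),\eta)$ and $\zeta<\eta$, then
$r(z)\cap T_\eta=r(z^\zeta)\cap T_\eta$.
\end{lemma}

\begin{proof}
Use induction on $\eta$. Let $\xi=\st(\ell(z),\eta)$. If $\xi=\zeta$, this is
(P2). Otherwise $\xi=\st(\zeta,\eta)$, and $z^\xi=(z^\zeta)^\xi$ by the
induction hypothesis. Apply (P2) to $z$ and to $z^\zeta$.
\end{proof}

A {\em thread below $y$} on a finite set $I\subs\ell(y)$ consists of stem
points $[\beta,y]\in T_\beta$, $\beta\in I$, with
\[
r([\beta,y])=\{[\xi,y]:\beta\le\xi\in I\}\cup r(y).
\]

\begin{lemma}\label{lm:thread}
Suppose that $\<A,r,\mc M\>$ satisfies (P1), that $y\in A$ satisfies (P2) and
(P3), and that $A$ contains a thread below $y$ on $I$. Assume that $I$ contains
every ordinal below $\ell(y)$ of the form $\st(\beta,\eta)$ or $\pi_M(\beta)$,
where $\beta\in I$, $\eta\in\ell[A]$ and $M\in\mc M$. Then the points of the
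thread satisfy (P2) and (P3).
\end{lemma}

\begin{proof}
(P2) is trivial for $\eta\notin\ell[A]$. Let $\xi$ be $\st(\beta,\eta)$ or
$\pi_M(\beta)$. If $\xi<\ell(y)$, the rows of $[\beta,y]$ and $[\xi,y]$ agree
from level $\xi$ on. Otherwise $\xi$ is $\st(\ell(y),\eta)$ or
$\pi_M(\ell(y))$, respectively, and we use the same requirement for $y$.
\end{proof}

\begin{lemma}\label{lm:dense}
Let $q\in P$.
\begin{enumerate}[(a)]
\item For each $x\in T$ there is $p\le q$ with $x\in A_p$.
\item If $x\in A_q$ and $\alpha<\ell(x)$, there are $p\le q$ and
$z\in A_p\cap S\cap T_\alpha$ with $r_p(z)\cap A_q=r_q(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $x\notin A_q$, add it with row $\{x\}$. (b) Take a finite
$b\supseteq\ell[A_q]\cup\{\alpha\}$ closed under $\st$ and under $\pi_M$ for
$M\in\mc M_q$. Add a thread of new points below $x$ on $b\cap\ell(x)$, and use
Lemma \ref{lm:thread}. In both cases the old rows are left unchanged.
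\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{lm:amalg}
Let $N$ be a tight model, $P,\mc D\in N$ and $q\in\mc D\subs P$. If $N$ is
countable, assume that $N\cap\lambda\in\mc M_q$. Then some $p\in\mc D\cap N$ is
compatible with $q$.
\end{lemma}

\begin{proof}
{\bf Projecting to $N$.}
The condition $q$ satisfies (P3) for $N$ even if $N$ is uncountable. Indeed,
the only nontrivial case is that of a stem point $z$ on a level
$\alpha\notin N$ with $\delta=\pi_N(\alpha)<\om_3$. Since $\om_1\subs N$, we
have $\cf(\delta)=\om_2$, so $\delta\notin\acc(C_\eta)$ for $\eta>\delta$. By
Lemma \ref{lm:tight}(a), $\st(\alpha,\eta)=\st(\delta,\eta)\in N$ for all
$\eta\in N\cap(\delta,\om_3)$. Hence $\delta\in\Tr(\alpha,\eta)$ for these
$\eta$. As $T_\delta\subs S$, Lemma \ref{lm:iterate} shows that $u=z^\delta$
works.

Put $A_0=A_q\cap N$. For $z\in A_q$ let $\sigma z\in A_0\cup\{*\}$ be the point
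given by (P3) for $N$. It is the unique element of $r_q(z)\cap A_0$ on level
$\pi_N(\ell(z))$ if there is one, and $*$ otherwise. Put $\sigma{*}=*$.

\medskip\noindent{\bf Choosing $p$.}
Apply Lemma \ref{lm:closure} to $\ell[A_q]$, $\mc M_q\cup\{N\}$ and $N$ to get
$b$. Let
\[
R=b\cap N,\qquad \Delta=\pi_N[b\setm N]\subs R\cup\{\om_3\}.
\]
For $\delta\in\Delta$ the ordinal $\gamma_\delta=\sup(N\cap\delta)$ belongs to
$(b\cap\acc(N))\setm N$. Choose $\beta_\delta\in N\cap\gamma_\delta$ above
$b\cap\gamma_\delta$ and above each of the sets $C_\eta\cap\gamma_\delta$
($\eta\in b$) and $M\cap\gamma_\delta$ ($M\in\mc M_q$) which is bounded in
$\gamma_\delta$. Put
\[
J_\delta=(\beta_\delta,\delta),\qquad G_\delta=(\beta_\delta,\gamma_\delta).
\]
The intervals $(\beta_\delta,\delta]$ are pairwise disjoint, $G_\delta$ misses
$b$, and $b\setm R$ is the union of the sets
$b\cap J_\delta=b\cap[\gamma_\delta,\delta)$. By coherence,
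\begin{equation}\label{eq:step}
\text{if $\alpha\in G_\delta$ and $\alpha<\eta\in b$, then }
\st(\alpha,\eta)=\st(\gamma_\delta,\eta)\in b\ \text{ or }\
\st(\alpha,\eta)=\st(\alpha,\gamma_\delta).
\end{equation}

Call $M\in\mc M_q$ {\em high} if $N$ is countable and $h(N)\le h(M)$. If
$M\in\mc M_q$ meets $G_\delta$, then $\gamma_\delta\in\acc(M)$, and so $M$ is
high. For countable $N$ this follows from Lemma \ref{lm:tight}(d). For
uncountable $N$ the case cannot occur, since $\cf(\gamma_\delta)=\om_1$. By
Lemma \ref{lm:tight}(e) or by countable closure, some countable $Z\in N$ covers
$M\cap N\cap\lambda$ for all $M\in\mc M_q$ which are not high.

By elementarity there are $p\in\mc D\cap N$ and a bijection
$\varphi:A_q\to A_p$ such that
\begin{itemize}
\item $\varphi$ fixes $A_0$ pointwise, $\varphi z\in S$ iff $z\in S$, and
$r_p(\varphi z)=\varphi[r_q(z)]$;
\item if $\ell(z)\in J_\delta$, then $\ell(\varphi z)\in J_\delta$;
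\item if $z\notin A_0$ and $\ell(z)\in R$, then $\ell(\varphi z)=\ell(z)$ and
the second coordinate of $\varphi z$ is not in $Z$.
\end{itemize}
Indeed, $q$ and the identity have these properties, which can be expressed with
parameters from $N$. We have $A_p\cap A_q=A_0$, and $M\subs N$ for
$M\in\mc M_p$. Each point of $A_p\setm A_0$ either has its level in some
$G_\delta$, or is a non-stem point with level in $R$. Also,
\begin{equation}\label{eq:low}
\text{if $M\in\mc M_q$ is not high, then $M\cap A_p\subs A_0$.}
\end{equation}
Extend $\sigma$ to $A_p$ by $\sigma(\varphi z)=\sigma z$. Then
$r_p(z)\cap A_0=r_q(\sigma z)\cap A_0$ for $z\in A_p$. If $\ell(z)\in G_\delta$,
then $\sigma z$ is the unique element of $r_p(z)\cap A_0\cap T_\delta$, or $*$
if there is none. For such $z$,
\begin{equation}\label{eq:sigma}
\text{if $\zeta\in\Tr(\ell(z),\gamma_\delta)$ and $\zeta<\gamma_\delta$, then
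$\sigma(z^\zeta)=\sigma z$,}
\end{equation}
where $z^\zeta$ is computed in $p$. If $\delta=\om_3$, both sides are $*$.
Otherwise $\zeta\in\Tr(\ell(z),\delta)$ by Lemma \ref{lm:tight}(b), and Lemma
\ref{lm:iterate} applies.

\medskip\noindent{\bf The new levels.}
Call $\eta\in G_\delta\setm N$ a {\em clone} if $\eta\in\acc(C_\zeta)$ for some
$\zeta\in N\cap\Tr(\eta,\gamma_\delta)$. This $\zeta$ is the term preceding
$\eta$ in the walk, so it is unique, and we denote it by $t\eta$. Then
$t\eta\in G_\delta$, and by coherence and Lemma \ref{lm:tight}(c),
\begin{equation}\label{eq:clone}
\st(\alpha,\eta)=\st(\alpha,t\eta)\text{ for }\alpha<\eta,\qquad
\eta\in M\in\mc M_q\Longrightarrow t\eta\in M.
\end{equation}
Fix a finite $c_0\supseteq b\cup\ell[A_p]$ closed under $\st$ and under $\pi_M$
for $M\in\mc M_p\cup\mc M_q$. Let $c_1$ consist of the elements of $c_0$ which
are in $N\cup b$ or are clones.

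\begin{claim}\label{cl:closed}
Let $\alpha\in c_1\cap J_\delta$. Let $\xi$ be $\st(\alpha,\eta)$ with
$\eta\in c_1$, or $\pi_M(\alpha)$ with $M\in\mc M_p\cup\mc M_q$. If
$\xi<\delta$, then $\xi\in c_1$.
\end{claim}

\begin{proof}
We must show that $\xi$ is in $N\cup b$ or is a clone. Write
$\gamma=\gamma_\delta$.

Let $\xi=\st(\alpha,\eta)$. By \eqref{eq:clone} it suffices to treat arbitrary
$\eta\in N\cup b$. Suppose first that $\eta\in N$, and put
$\alpha'=\pi_N(\alpha)$. If $\xi\ge\alpha'$, then $\xi=\st(\alpha',\eta)\in N$.
Otherwise $\alpha\notin N$, and $\xi=\st(\alpha,\alpha')$ by Lemma
\ref{lm:tight}(a). If $\alpha\in b$, this is in $b$. If $\alpha$ is a clone,
then $\alpha\in C_{t\alpha}\cap\alpha'=C_{\alpha'}$, again by Lemma
\ref{lm:tight}(a), so $\xi=\alpha$.

Now suppose $\eta\in b$. By the closure of $b$ and \eqref{eq:step}, we may
assume that $\alpha\in G_\delta$ and $\xi=\st(\alpha,\gamma)$. If $\alpha\in N$,
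then $\xi\in N$ by Lemma \ref{lm:tight}(c). If $\alpha$ is a clone, then
$\xi=\st(t\alpha,\gamma)\in N$.

Let $\xi=\pi_M(\alpha)$. If $M\in\mc M_p$, then $\xi\in N$. Let $M\in\mc M_q$.
If $\alpha\in b$ or $M$ misses $G_\delta$, then $\xi\in b$. So assume that
$\alpha\in G_\delta$, $\gamma\in\acc(M)$, and $\alpha<\xi\notin N$. If $\alpha$
is a clone and $t\alpha\le\xi$, replace $\alpha$ by $t\alpha$. Two cases remain.
\begin{itemize}
\item $\alpha$ is a clone and $\xi<t\alpha$. Put $\zeta=t\alpha$. Then
$\zeta\in\Tr(\xi,\gamma)$, so $\zeta\in M$, and $\alpha\in C_\zeta$.
\item $\alpha\in N$. Put $\zeta=\min((M\cap N\cap\om_3)\setm\alpha)>\xi$. By
Lemma \ref{lm:walk}, $\zeta\in\Tr(\xi,\gamma)$. We have
$\st(\alpha,\zeta)<\xi$, since otherwise $\st(\alpha,\zeta)=\st(\xi,\zeta)$
would lie in $M\cap N\cap[\alpha,\zeta)$.
\end{itemize}
In both cases $\xi\in\acc(C_\zeta)$ by Lemma \ref{lm:tight}(a), so $\xi$ is a
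clone.
\end{proof}

\noindent{\bf The common extension.}
Call the points of $A_p\cup A_q$ {\em old}. For each $\delta\in\Delta$ and each
$y\in A_p$ with $\ell(y)\in(\beta_\delta,\delta]$, take distinct new stem points
$[\eta,y]\in T_\eta$ for $\eta\in c_1\cap(\beta_\delta,\ell(y))$. They will form
a thread below $y$. We read $[\eta,*]$ as $*$, and omit it from rows. Let $A$
consist of the old and the new points, so $\ell[A]\subs c_1$.

For old $z$, let $z_p=z$ if $z\in A_p$ and $z_p=\sigma z$ otherwise. Define
$z_q$ symmetrically. Put
\[
r(z)=r_p(z_p)\cup Q(z)\cup K(z),
\]
where
\begin{align*}
Q(z)&=\begin{cases}
r_q(\sigma z)\cup\{[\eta,\sigma z]:\eta\in b\cap J_\delta\}
 &\text{if }\ell(z)\in G_\delta,\\
r_q(z_q)&\text{if $\ell(z)$ is in no $G_\delta$,}
\end{cases}\\
K(z)&=\{[\eta,(z_p)^{t\eta}]:\eta\in c_1\text{ is a clone},\ \eta>\ell(z)\}.
\end{align*}
Here $(z_p)^{t\eta}$ is computed in $p$. The rows of the new points are given
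by the definition of a thread.

For old $z$ we have $r(z)\cap A_p=r_p(z_p)$ and $r(z)\cap A_q=r_q(z_q)$, because
these two sets have the same trace on $A_0$. The row of $[\eta,y]$ contains the
same old points as that of $y$. So $\<A,r,\mc M_p\cup\mc M_q\>$ extends $p$ and
$q$, provided it is a condition.

It satisfies (P1). Indeed, the levels common to $A_p$ and $A_q$ lie in $R$,
where all old stem points belong to $A_0$. The new points in the row of an old
point lie on distinct levels outside $N$, on which that row has no old points.

By Lemma \ref{lm:thread} and Claim \ref{cl:closed}, it is enough to check (P2)
and (P3) for old points. They are trivial for non-stem points. So fix an old
stem point $z$ and put $\alpha=\ell(z)$. Either $z\in A_q$, or $z\in A_p$ and
$\alpha\in G_\delta$ for some $\delta$. We shall use that, for old $v$,
\begin{equation}\label{eq:det}
\text{if $\eta\in c_1$ is a clone above $\ell(v)$, then $r(v)\cap T_\eta$ is
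determined by $v^{t\eta}$.}
\end{equation}

\begin{claim}
$z$ satisfies (P2).
\end{claim}

\begin{proof}
Let $\eta>\alpha$, $\xi=\st(\alpha,\eta)$ and $u=z^\xi$.

{\em Step 1. If $\eta\in N$, then $u$ is old or $*$, and $r(z)$, $r(u)$ agree
on $A_p\cap T_\eta$.}

Let $\alpha'=\pi_N(\alpha)$. If $\xi\ge\alpha'$, then
$\xi=\st(\alpha',\eta)\in N$ and $u=(z_p)^\xi$ as computed in $p$. The point
$z_p$ is $*$ or lies on level $\alpha'$, so (P2) in $p$ applies. If
$\xi<\alpha'$, then $z\in A_q$, and $\xi=\st(\alpha,\alpha')\in b$ by Lemma
\ref{lm:tight}(a). So $u\in A_q\cup\{*\}$, and (P2) in $q$ for the level
$\alpha'$ gives $\sigma u=\sigma z$. Hence $r(u)\cap A_p=r(z)\cap A_p$.

{\em Step 2. If $\eta\in b$, then $r(z)$, $r(u)$ agree on
$T_\eta\setm(A_p\setm A_0)$.}

For $z\in A_q$ we have $\xi\in b$, and this is (P2) in $q$. Otherwise let
$\alpha\in G_\delta$ and $y=\sigma z$, and use \eqref{eq:step}.
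\begin{itemize}
\item If $\xi\ge\delta$, then $\xi=\st(\delta,\eta)\in b$ and $u=y^\xi$. Apply
(P2) in $q$ to $y$.
\item If $\gamma_\delta\le\xi<\delta$, then $\xi\in b$ and $u=[\xi,y]$. On the
set in question, both rows are $\{[\eta,y]\}$ if $\eta<\delta$, and
$r_q(y)\cap T_\eta$ if $\eta\ge\delta$.
\item If $\xi<\gamma_\delta$, then $\xi=\st(\alpha,\gamma_\delta)\in N$. So
$u\in A_p\cup\{*\}$, and $\sigma u=\sigma z$ by \eqref{eq:sigma}. Hence the
$Q$-parts of the two rows are equal.
\end{itemize}

On a level in $N\setm b$, rows of old points contain only points of $A_p$. On a
level in $b\setm N$ there are no points of $A_p$. So the two steps prove (P2)
for $\eta\in N\cup b$. If $\eta\in c_1$ is a clone, then $\xi=\st(\alpha,t\eta)$.
By Step 1, $u$ is old or $*$, and $u^{t\eta}=z^{t\eta}$. Now apply
\eqref{eq:det}. For $\eta\notin c_1$ there is nothing to prove.
\end{proof}

\begin{claim}
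$z$ satisfies (P3).
\end{claim}

\begin{proof}
If $M\in\mc M_p$, then $M\subs N$, so $r(v)\cap M=r_p(v_p)\cap M$ for all old
$v$. Moreover, $z_p$ is $*$ or lies on level $\pi_N(\alpha)$, and
$\pi_M(\pi_N(\alpha))=\pi_M(\alpha)$. So (P3) in $p$ applies.

Let $M\in\mc M_q$ and $\xi=\pi_M(\alpha)$. We may assume $\xi<\om_3$. Let
$\zeta=\pi_{M\cap N}(\alpha)$. Suppose $M$ is high, $\zeta<\om_3$, and
$v\in A_p$ is a stem point with $\alpha\le\ell(v)\le\zeta$. Then
\begin{equation}\label{eq:zeta}
r_p(v)\cap M=r_p(v^\zeta)\cap M.
\end{equation}
Indeed, the levels involved lie in $M\cap N$. Above $\zeta$ we use Lemmas
\ref{lm:walk} and \ref{lm:iterate}. On level $\zeta$, either $v=v^\zeta$, or
$\cf(\zeta)=\om_2$ and so $T_\zeta\subs S$.

\smallskip\noindent{\bf Case 1.} {\em $z\in A_q$, or $\alpha\in G_\delta$ and
$M$ misses $G_\delta$.}

Then $\xi\in b$. Choose $u$ as follows.
\begin{itemize}
\item If $z\in A_q$, take $u$ from (P3) for $z$ in $q$.
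\item If $\alpha\in G_\delta$ and $\xi\ge\delta$, take $u$ from (P3) for
$\sigma z$ in $q$ (and $u=*$ if $\sigma z=*$).
\item If $\alpha\in G_\delta$ and $\xi<\delta$, take $u=[\xi,\sigma z]$.
\end{itemize}
In each case $u\in(M\cap T_\xi)\cup\{*\}$. The rows $r(z)$ and $r(u)$ agree on
$M\cap A_q$, and on the new points of $M$ whose level is in $b$.

Next we show that they agree on $M\cap(A_p\setm A_0)$. By \eqref{eq:low} we may
assume that $M$ is high, and clearly we may assume $\zeta<\om_3$. Starting from
$\xi$ and applying $\pi_N$ and $\pi_M$ alternately, we stay in the finite set
$b$ and stop at $\zeta$. So $\zeta\in R$. Write $r(z)\cap A_p=r_p(v)$ and
$r(u)\cap A_p=r_p(v')$, with $v=z_p$, and with $v'=\sigma u$ in the first two
cases and $v'=\sigma z$ in the third. Each of $v,v'$ is either $*$, or a
non-stem point of $A_0$, or a stem point with level in $[\alpha,\zeta]$. By
\eqref{eq:zeta}, the traces of the two rows on $M\cap(A_p\setm A_0)$ are
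determined by $v^\zeta$ and $(v')^\zeta$. These points lie in
$(A_0\cap M)\cup\{*\}$, so they are equal by the previous paragraph.

Finally, let $\eta\in M\cap c_1$ be a clone above $\alpha$. Then $\eta>\xi$, and
in the third case $\eta>\delta$, so that there $r(u)$ agrees with $r(\sigma z)$
on $T_\eta$. By \eqref{eq:clone}, $t\eta\in M\cap N$, so $z^{t\eta}=u^{t\eta}$.
By \eqref{eq:det}, the rows agree on $T_\eta$.

\smallskip\noindent{\bf Case 2.} {\em $\alpha\in G_\delta$ and $M$ meets
$G_\delta$.}

Then $M$ is high. By Lemma \ref{lm:walk}, $\zeta\in\Tr(\alpha,\gamma_\delta)$,
and $\zeta<\gamma_\delta$. Put $y=z^\zeta\in A_p\cup\{*\}$. Let $u=y$ if
$\xi=\zeta$, and $u=[\xi,y]$ if $\xi<\zeta$. The latter point is defined because
$\xi\in c_1$ by Claim \ref{cl:closed}.

Let $\eta\in M\cap c_1\cap[\xi,\zeta)$. It is not in $N\cup b$, so it is a
clone. Since $t\eta\in M\cap N$, we have $t\eta\ge\zeta$. Since
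$\zeta\in\Tr(\eta,\gamma_\delta)$, we have $t\eta\le\zeta$. So $t\eta=\zeta$,
and on level $\eta$ both $r(z)$ and $r(u)$ are $\{[\eta,y]\}$.

From level $\zeta$ on, $r(u)$ agrees with $r(y)$. The rows $r(z)$ and $r(y)$
agree on $M\cap A_p$ by \eqref{eq:zeta}, and their $Q$-parts are equal by
\eqref{eq:sigma}. They agree on the clone levels in $M$ above $\zeta$ by
\eqref{eq:clone} and \eqref{eq:det}. Thus $r(z)\cap M=r(u)\cap M$.
\end{proof}

So $p$ and $q$ have a common extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:space}]
Let $\mc D$ be an antichain, and take an uncountable tight model $N$ containing
$P$ and $\mc D$. By Lemma \ref{lm:amalg}, $\mc D\subs N$. So $P$ is
$\om_2$-c.c.

Suppose that $q_0$ forces $\dot f:\om\to\om_1$. Take a countable tight $N$
containing $P$, $q_0$ and $\dot f$. Since $A_{q_0}\subs N$, adding
$N\cap\lambda$ to $\mc M_{q_0}$ gives a condition $q_1\le q_0$. If $q\le q_1$
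decides $\dot f(n)$, then by Lemma \ref{lm:amalg} it is compatible with a
condition in $N$ deciding $\dot f(n)$. So $q_1$ forces that $\dot f$ is bounded
by $h(N)$. Hence $P$ preserves cardinals.

Let $\mc G$ be generic. Put $r(z)=\bigcup\{r_p(z):p\in\mc G,\ z\in A_p\}$ and
$U_x=\{z:x\in r(z)\}$. Give $T$ the topology generated by the sets $U_x$ and
their complements. It is Hausdorff, because distinct points have distinct rows.
Condition (X1) follows from (P1), and (X2) from Lemma \ref{lm:dense}. Condition
(X3) follows from (P1) and (P2), as $C_{\xi+1}=\{\xi\}$.

To see that $U_y$ is compact, let $\mc U$ be an ultrafilter on $T$ containing
$U_y$. Put $F=\{x:U_x\in\mc U\}$, and pick $x\in F$ of least level. Let
$p\in\mc G$ with $x\in A_p$. Since $A_p$ is finite, $F\cap A_p=r(z)\cap A_p$ for
some $z$. By the definition of the order, this set is $r_p(x')$ for some
$x'\in A_p$. Then $x'\in F$ and $x\in r_p(x')$, so $x'=x$ by minimality. Hence
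$F=r(x)$, and $\mc U$ converges to $x\in U_y$.

The $\lambda$ sets $U_x\cap T_0$, $x\in T_1$, are distinct subsets of a
countable set, so $2^\om\ge\lambda$. The reverse inequality holds because $P$ is
$\om_2$-c.c.\ and $|P|^{\om_1}=\lambda$.
\end{proof}

\section{Space construction}\label{sc:construction}

We now work in the extension given by Theorem \ref{tm:space}. Call $Y\subs T$ a
{\em base} of height $\mu\le\om_3$ if $Y\subs T_{<\mu}$, $Y$ meets $T_\xi$ for
every $\xi<\mu$, and $S\cap T_\xi\subs Y$ whenever $\xi+1<\mu$. By (X1), a base
is open. We write $\hat Z$ for the one-point compactification of $Z$. If $Z$ has
height $\nu>0$ and all its levels are infinite, then the new point is the only
point on level $\nu$ of $\hat Z$.

\begin{lemma}\label{lm:insert}
Let $Y$ be a base of height $\mu$, and let $\<\alpha_\xi:\xi<\mu\>$ be strictly
increasing and continuous with $\alpha_0=0$. For each $x\in Y\cap T_{\xi+1}$ let
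$Z_x$ be a compact scattered space with $|I_0(Z_x)|=\om$, whose last level is
level $\alpha_{\xi+1}-\alpha_\xi$ and is a singleton. Then there is an LCS space
$Y^*$ whose nonempty levels have the following sizes:
\[
|I_{\alpha_\xi}(Y^*)|=|Y\cap T_\xi|,\qquad
|I_{\alpha_\xi+\nu}(Y^*)|=\sum_{x\in Y\cap T_{\xi+1}}|I_\nu(Z_x)|
\quad(0<\nu<\alpha_{\xi+1}-\alpha_\xi).
\]
\end{lemma}

\begin{proof}
The space is a resolution of $Y$ in the sense of Fedorchuk. Let $L$ be the set
of points of $Y$ on successor levels. For $x\in L\cap T_{\xi+1}$, identify
$I_0(Z_x)$ with the countably infinite set $B_x=U_x\cap T_\xi$. Define
$f_x:Y\setm\{x\}\to Z_x\oplus\{\infty\}$ to be $v$ on $U_v$ for $v\in B_x$, and
$\infty$ outside $U_x$. By (X3), $f_x$ is well defined and locally constant. Let
$Y^*$ consist of those
\[
(y,t)\in Y\times\prod_{x\in L}(Z_x\oplus\{\infty\})
\]
for which $t_x=f_x(y)$ whenever $x\ne y$, and $t_y\in Z_y\setm B_y$ if $y\in L$.
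This set is closed, because $f_x$ omits $v$ and $\infty$ on
$U_x\setm(U_v\cup\{x\})$. So $Y^*$ is locally compact and Hausdorff.

The fibre over $y\notin L$ is one point, with a neighborhood base consisting of
the preimages of the neighborhoods $V$ of $y$. The fibre over $x\in L$ is a copy
of $Z_x\setm B_x$. A basic neighborhood of its point $a$ is
$\{(y,t)\in Y^*:y\in V,\ t_x\in W\}$, where $V$ is a neighborhood of $x$ and $W$
is a neighborhood of $a$ in $Z_x$.

Give the point over $y\in T_\xi\setm L$ the rank $\alpha_\xi$. For
$x\in L\cap T_{\xi+1}$, give $a\in I_\nu(Z_x)$, $\nu>0$, the rank
$\alpha_\xi+\nu$. In the fibre over any $y\in Y\cap T_\xi$ the largest rank is
$\alpha_\xi$, and it is attained exactly once. Taking $V=U_y$, and a suitable $W$
if $y\in L$, we see that each point has a neighborhood in which all other points
have smaller rank.

Conversely, if $\beta$ is below the rank of a point, then each of its
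neighborhoods contains another point of rank $\ge\beta$. Over limit levels this
follows from (X2). For $a\in I_\nu(Z_x)$, the set $W$ meets all lower levels of
$Z_x$ and contains infinitely many $v\in B_x$. Almost all of these lie in $V$,
and the fibres over them contain points of rank $\alpha_\xi$. Hence the rank is
the Cantor--Bendixson rank.
\end{proof}

\begin{lemma}\label{lm:thin}
For $0<\theta<\om_4$ there is an LCS space $W_\theta$ of height $\theta$ whose
levels are all countably infinite.
\end{lemma}

\begin{proof}
Let $W_1=\om$ and $W_{\theta+1}=\om\times\hat W_\theta$. For limit $\theta$,
apply Lemma \ref{lm:insert} to $Y=S\cap T_{<\cf(\theta)}$, a continuous cofinal
sequence in $\theta$, and the spaces $\hat W_{\alpha_{\xi+1}-\alpha_\xi}$.
\end{proof}

\begin{lemma}\label{lm:tail}
Let $0<\beta<\theta<\om_4$ and $\om\le\kappa\le\lambda$. For $i<\kappa$ let $Z_i$
be a possibly empty LCS space of height $\le\theta-\beta$ with $I_0(Z_i)$
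countable. Then there is an LCS space of height $\theta$ whose levels up to and
including $\beta$ have size $\om$, and whose level $\beta+\nu$ has size
$\kappa+\sum_{i<\kappa}|I_\nu(Z_i)|$ for $0<\nu<\theta-\beta$.
\end{lemma}

\begin{proof}
Let $Y$ consist of $S\cap T_{<2}$ and $\kappa$ points of $T_2$. Put
$\alpha_1=\beta$ and $\alpha_2=\theta$. In Lemma \ref{lm:insert}, use
$\hat W_\beta$ at the points of level $1$, and the one-point compactification of
$Z_i\oplus W_{\theta-\beta}$ at the $i$th point of level $2$. Then remove the
last level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}]
By induction on $\theta>0$ we realize each sequence $s$ as in the theorem by a
space of height exactly $\theta$. We may assume $s_0=\om$, since isolated points
can be added afterwards. The case $\theta=1$ is trivial.

For $\beta<\beta'<\theta$ the induction hypothesis gives a space
$Z(\beta,\beta')$ realizing $s\restriction[\beta,\beta')$, reindexed from $0$ and
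with its first term replaced by $\om$. It suffices to find finitely many spaces
of height $\le\theta$ whose level sizes have pointwise maximum $s$, and to take
their topological sum.

\smallskip\noindent{\bf Case 1.} {\em $\theta=\eta+1$.}

We use $Z(0,\eta)$ and one more space, whose level sizes are bounded by $s$ and
whose level $\eta$ has size $s_\eta$.

Suppose that $\eta=1$, or that $\eta$ is a limit with $\cf(\eta)\le\om_1$. Put
$\mu=\cf(\eta)$, and let $Y$ consist of $S\cap T_{<\mu}$ and $s_\eta$ points of
$T_\mu$. Apply Lemma \ref{lm:insert} with $\alpha_\mu=\eta$ and the spaces
$\hat W_{\alpha_{\xi+1}-\alpha_\xi}$.

Otherwise $\eta>1$ is a successor or $\cf(\eta)\ge\om_2$. By \eqref{star}, there
is $0<\beta<\eta$ with $s_\xi\ge s_\eta$ for all $\xi\in(\beta,\eta]$. Apply
Lemma \ref{lm:tail} with $\kappa=s_\eta$ and empty $Z_i$.

\smallskip\noindent{\bf Case 2.} {\em $\theta$ is a limit, and
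$s_\xi\ge\cf(\theta)$ on some interval $(\beta,\theta)$ with $0<\beta<\theta$.}

Choose $\theta_i\in(\beta,\theta)$, $i<\cf(\theta)$, cofinal in $\theta$. Use
$Z(0,\beta+1)$ together with the space given by Lemma \ref{lm:tail} for
$\kappa=\cf(\theta)$ and $Z_i=Z(\beta,\theta_i)$.

\smallskip\noindent{\bf Case 3.} {\em $\theta$ is a limit and Case 2 fails.}

Put $\mu=\cf(\theta)$. Then $\om<\mu\le\om_3$, and there is a least
$\kappa<\mu$ which $s$ takes cofinally often. Fix $0<\beta<\theta$ with
$s\ge\kappa$ on $(\beta,\theta)$. Choose a continuous cofinal sequence
$\<\alpha_\xi:\xi<\mu\>$ with $\alpha_0=0$, whose other terms are limit points of
$s^{-1}\{\kappa\}$ above $\beta$. By \eqref{star}, $s_{\alpha_\xi}=\kappa$
whenever $\cf(\xi)=\om_2$.

Let $Y$ consist of $S\cap T_{<\mu}$ and $s_{\alpha_\xi}$ points of $T_\xi$ for
each limit $\xi<\mu$ with $\cf(\xi)\le\om_1$. Apply Lemma \ref{lm:insert} with
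$Z_x=\hat Z(\alpha_\xi,\alpha_{\xi+1})$ for $x\in Y\cap T_{\xi+1}$. The resulting
space has the sizes prescribed by $s$, except that its levels $\alpha_{\xi+1}$,
and its levels $\alpha_\xi$ with $\cf(\xi)=\om_2$, are countable.

Repeat the construction with each $\alpha_{\xi+1}$ replaced by
$\alpha_{\xi+1}+1$. This second space has the right size on the levels
$\alpha_{\xi+1}$. The remaining levels are supplied by Lemma \ref{lm:tail},
applied to $\beta$, $\kappa$ and empty $Z_i$.
\end{proof}

\section{An upper bound}\label{sc:bound}

In this section we work in ZFC. Fix an infinite cardinal $\kappa$ and put
\[
\mu=\kappa^{+4},\qquad \Sigma=\{i<\mu:\cf(i)=\kappa^{+3}\}.
\]
We first prove a guessing principle for regressive functions.

\begin{lemma}\label{lm:guess}
There is a family $\mc A$ of at most $\mu$ subsets of $\Sigma$, each of order
type $\kappa^+$, such that for every regressive $g:\Sigma\to\mu$ there is
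$A\in\mc A$ with $\sup g[A]<\min A$.
\end{lemma}

\begin{proof}
Since $\mu$ is a finite successor of $\kappa^+$, there is a cofinal family
$\mc Z\subs[\mu]^{\kappa^+}$ of size $\mu$. For regressive $f:\Sigma\to\mu$ and
$j<\mu$ put
\[
\Sigma(f,j)=\{i\in\Sigma:f(i)\le j<i\}.
\]
Let $\mc A(f)$ consist of the initial segments of type $\kappa^+$ of those sets
$Z\cap\Sigma(f,j)$, with $Z\in\mc Z$ and $j<\mu$, which have size $\kappa^+$.

Suppose that no $\mc A(f)$ works. By recursion define
$f_\zeta=\sup_{\xi<\zeta}g_\xi$ for $\zeta\le\kappa^{++}$, where $g_\xi$ is a
counterexample for $\mc A(f_\xi)$. These functions are regressive, because the
elements of $\Sigma$ have cofinality $\kappa^{+3}$. Put $f=f_{\kappa^{++}}$. By
Fodor's lemma there are $j$ and $Z\in\mc Z$ with $|Z\cap\Sigma(f,j)|=\kappa^+$.

The sets $Z\cap\Sigma(f_\zeta,j)$, $\zeta<\kappa^{++}$, decrease, and their
intersection is $Z\cap\Sigma(f,j)$. As $|Z|=\kappa^+$, one of them equals this
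intersection. For that $\zeta$, the first $\kappa^+$ elements of the set form a
member $A$ of $\mc A(f_\zeta)$ on which $g_\zeta\le f\le j<\min A$. This
contradicts the choice of $g_\zeta$.
\end{proof}

Let $X$ be an LCS space. For $x\in I_\alpha=I_\alpha(X)$ fix a compact open
$U_x$ with $U_x\setm I_{<\alpha}=\{x\}$. Recall that $I_\beta$ is dense in
$X\setm I_{<\beta}$. Call a level {\em small} if it is nonempty and has size
$\le\kappa$. The first assertion of the next lemma is the observation of
\cite[Proposition 1.1]{MS}.

\begin{lemma}\label{lm:bounded}
Suppose that $\cf(\delta)>\kappa^+$ and that cofinally many levels below
$\delta$ are small. Then $|I_\delta|\le\kappa$. Moreover, for every compact open
$V$ there is $\beta<\delta$ such that each set $U_x\setm I_{<\beta}$,
$x\in I_\delta$, is contained in $V$ or is disjoint from $V$.
\end{lemma}

\begin{proof}
A compact subset of $I_{<\delta}$ is contained in $I_{<\beta}$ for some
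$\beta<\delta$. Given $\kappa^+$ points of $I_\delta$, all pairwise
intersections of their sets $U_x$ therefore lie below a single small level
$\beta<\delta$. The sets $U_x\cap I_\beta$ are then nonempty and pairwise
disjoint, which is impossible. For the second assertion, bound in the same way
the sets $U_x\setm V$ for $x\in I_\delta\cap V$, and the sets $U_x\cap V$ for
$x\in I_\delta\setm V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:bound}]
Suppose that $e$ is a strictly increasing map from $\mu^+$ to the indices of
small levels of $X$. Let $\mc A$ be as in Lemma \ref{lm:guess}. Take a
continuous increasing chain $\<M_i:i<\mu\>$ of elementary submodels of a large
$H(\chi)$, each of size $\mu$, such that $\<M_j:j\le i\>\in M_{i+1}$,
$\mu+1\subs M_0$, and $M_0$ contains $X$, $\<U_x:x\in X\>$, $e$ and $\mc A$. Then
$\mc A\subs M_0$. Put
\[
m_i=M_i\cap\mu^+,\qquad \delta_i=\sup e[m_i],\qquad m=\sup_{i<\mu}m_i<\mu^+.
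\]
Let $V=U_y$ for some $y\in I_{e(m)}$.

The sequence $\<\delta_i:i<\mu\>$ is strictly increasing and continuous. By
Lemma \ref{lm:bounded}, for $i\in\Sigma$ there is $g(i)<i$ such that each set
$U_x\setm I_{<\delta_{g(i)}}$, $x\in I_{\delta_i}$, is contained in $V$ or is
disjoint from $V$. Choose $A\in\mc A$ with $j=\sup g[A]<\min A$, and let
$\beta=e(m_j)$. Then $\delta_j\le\beta<\delta_{j+1}$, $\beta\in M_{j+1}$ and
$I_\beta\subs M_{j+1}$.

For $i\in A$ pick $x_i\in V\cap I_{\delta_i}$ and
$z_i\in U_{x_i}\cap I_\beta\subs V$. Since $|I_\beta|\le\kappa$, some $z$ equals
$z_i$ for cofinally many $i\in A$. For $k\in A$ put
\[
H_k=\bigcup\{U_x\cap I_\beta: i\in A\cap k,\ x\in I_{\delta_i},\ z\in U_x\}.
\]
Each set in this union contains $z\in V$, so $H_k\subs V$ by the choice of $g$.
Also $H_k\in M_{k+1}$. The sets $H_k$ form an increasing $\kappa^+$-sequence of
subsets of $I_\beta$, so they are constant from some $k\in A$ on. Fix this $k$.

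Since $\overline{H_k}\subs V$, there is a least $\nu<\mu^+$ with
$\overline{H_k}\subs I_{<e(\nu)}$. By elementarity $\nu\in M_{k+1}$, so
$e(\nu)<\delta_{k+1}$. On the other hand, choose $i\in A$ above $k$ with
$z_i=z$. Then $U_{x_i}\cap I_\beta\subs H_k$, so $x_i\in\overline{H_k}$. But
$x_i$ lies on level $\delta_i\ge\delta_{k+1}$, a contradiction.
\end{proof}

\end{document}
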